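# Folded Morse flow trees compute the Hecke algebra of every complex reflection group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yuan showed that folded Morse flow trees for $\kappa$ wrapped cotangent fibres of the plane compute the Hecke algebra of $\mathfrak S_\kappa$ over $\mathbb Z_2[[\hbar]]$. We extend this to every finite complex reflection group, with integer coefficients, independent parameters and no completion. There are only finitely many trees, and their signed count is the multiplication of the Hecke algebra over $\mathbb Z[\hbar_r]$. The proof uses no holomorphic curves. Its first step shows that straight line segments form a basis of the Hecke algebra. This also gives a case-free proof of the Broué–Malle–Rouquier freeness theorem, and freeness over all parabolic subalgebras.

## 1. Introduction

### 1.1. Earlier results

Yuan [Y] introduced folded Morse flow trees and proved
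$$\operatorname{End}_{Mor}\Big(\bigsqcup_{i=1}^\kappa T^*_{q_i}\mathbb R^2\Big)\cong H_\kappa\quad\text{over }\mathbb Z_2[[\hbar]].$$
His proof compares trees with holomorphic curves and uses the Floer computations of Tian–Yuan [TY] and Honda–Tian–Yuan [HTY1]. Folded trees were later applied to spectral networks [HTY2]. Honda, Krutowski, Tian and Yuan [HKTY1] gave a different Morse model, on loop spaces, defined over $\mathbb Z[[\hbar]]$ for closed surfaces. All these results concern symmetric groups.

The best result I know for other groups is Floer-theoretic [HKTY2]. Let a finite group $G$ act on a compact complex manifold $M$ with $\pi_2(M)\otimes\mathbb Q=0$. Then the degree zero bulk-deformed wrapped Floer cohomology of a regular fibre of $T^*[M/G]$ is Etingof's Hecke algebra over $\mathbb C[[\boldsymbol\hbar]]$.

Over $\mathbb C[[\boldsymbol\hbar]]$, the Hecke algebra of a finite reflection group is isomorphic to the group algebra. Here we obtain its integral polynomial form, which can be specialised to any characteristic and any parameter values.

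### 1.2. The Hecke algebra

Let $V$ be a finite-dimensional Hermitian space, with $\langle\,,\rangle$ linear in the first variable, and put $\omega=\operatorname{Im}\langle\,,\rangle$. Let $W\subset U(V)$ be a finite group generated by reflections. Let $X$ be the complement of the mirrors. By Steinberg's theorem, $W$ acts freely on $X$.

The pointwise stabiliser $W_H$ of a mirror $H$ is cyclic, of order $m=m_H$. Let $s=s_H$ be its generator of determinant $e^{2\pi i/m}$.

Let $R=\mathbb Z[\hbar_r]$, with one variable for each conjugacy class of reflections $r$. For $p,p'\in X/W$, let $\mathcal H(p,p')$ be the $R$-span of the homotopy classes of paths from $p$ to $p'$, modulo the relations
$$T^m=1+\sum_{j=1}^{m-1}\hbar_{s^j}T^j \tag{1.1}$$
inserted anywhere in a path. Here $T$ is the image of a small positive turn through $2\pi/m$ around a point lying on $H$ and on no other mirror. Products are concatenations, read from left to right.

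The Hecke algebra is $\mathcal H(W)=\mathcal H(p,p)$. It is the algebra of [BMR] with constant terms normalised to $1$, as in [HKTY2].

### 1.3. Folded flow trees

Fix $a_0>a_1>a_2$ and $b_0,b_1,b_2\in X$. The points of the orbits $O_i=Wb_i$ are called *labels*. For $\beta\in O_i$ put
$$F_\beta(x)=\tfrac12a_i|x|^2-\operatorname{Re}\langle x,\beta\rangle .$$
For $a_i>0$, the graph of $dF_\beta$ is the cotangent fibre over $\beta/a_i$, wrapped for time $1/a_i$.

For $i<j$ and $(\lambda,\rho)\in O_i\times O_j$, the function $F_\lambda-F_\rho$ has one critical point, the minimum $(\lambda-\rho)/(a_i-a_j)$. Let $C_{ij}$ be the free $R$-module on the $W$-orbits $[\lambda,\rho]$ of such pairs. All generators have degree zero, so, as in [Y], the product is the only operation.

A *folded flow tree* is a planar rooted tree with a continuous map $x$ to $V$, subject to the following conditions. Edges are parametrised away from the root.

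1. Each edge has a pair of distinct labels $(\beta,\gamma)\in O_i\times O_j$ with $i\le j$. It is a *stem* edge if $i<j$ and a *marginal* edge if $i=j$.
2. Each inner vertex has $k\ge2$ children. From left to right they are labelled $(\nu_0,\nu_1),\dots,(\nu_{k-1},\nu_k)$, where $(\nu_0,\nu_k)$ labels the parent edge.
3. The root edge has labels in $O_0\times O_2$ and is parametrised by $(-\infty,0]$. There are two stem leaves, with labels in $O_0\times O_1$ and $O_1\times O_2$, parametrised by $[0,\infty)$. All other edges have finite positive length.
4. On each edge,
$$\dot x=\nabla(F_\gamma-F_\beta)=\beta-\gamma-(a_i-a_j)x.$$
At the three infinite ends, $x$ converges to the critical point.
5. On a marginal leaf, $\beta=r\gamma$ for a reflection $r$, and the leaf ends on the mirror of $r$.

The *weight* of a tree is a product of local factors. Each marginal leaf contributes $\hbar_r$. Each vertex with a marginal child contributes
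$$\prod_{l=1}^{k-1}\operatorname{sgn}\omega(v_l,v_{l+1}), \tag{1.2}$$
where $v_1,\dots,v_k$ are the initial velocities of its children.

Define $\mu^2:C_{12}\otimes C_{01}\to C_{02}$ by summing the weights of trees modulo $W$. The stem leaves are the inputs and the root is the output.

For $W=\mathfrak S_\kappa$ and $V=(\mathbb R^2)^\kappa$, the $\kappa$ components of $x$ form a map from Yuan's ribbon graph to $\mathbb R^2$. So these are his trees, for quadratic functions and the flat metric.

### 1.4. Results

Write $\mathcal H_{ij}=\mathcal H(O_j,O_i)$.

**Theorem A.** *Let $W$ be any finite complex reflection group. For almost every $(b_0,b_1,b_2)$ the following hold.*

1. *There are finitely many folded flow trees, and none of the signs (1.2) is zero.*
2. *There are $R$-linear isomorphisms $\Phi_{ij}:\mathcal H_{ij}\to C_{ij}$, depending only on $b_i$ and $b_j$, such that*
$$\mu^2(\Phi_{12}h',\Phi_{01}h)=\Phi_{02}(h'h).$$
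*The straight segment from $\rho$ to $\lambda$ is sent to $[\lambda,\rho]$ plus a combination of generators $[\lambda',\rho']$ with $|\lambda'-\rho'|<|\lambda-\rho|$.*
3. *Suppose the $b_i$ lie in a sufficiently thin convex cone around a ray in $X$, as they do for small perturbations of three wrappings of one orbit of fibres. Then multiplication by the continuation generators $[b_1,b_2]$ and $[b_0,b_1]$ identifies $C_{01}$ and $C_{12}$ with $C_{02}$. The resulting algebra satisfies*
$$\operatorname{End}_{Mor}\cong\mathcal H(W)\quad\text{over }\mathbb Z[\hbar_r].$$
4. *If $W$ is a real reflection group on $V_{\mathbb R}$, then (1)–(3) also hold for almost every triple with $b_j\in e^{i\theta_j}V_{\mathbb R}$, the phases $\theta_j$ being allowed to vary. All trees are then trivalent and transversely cut out.*

For $\mathfrak S_\kappa$, the functions in (4) have the form required by condition (C4) of [Y]. Reducing modulo $2$ and completing recovers Yuan's isomorphism for these data. Theorem A concerns quadratic functions and the flat metric. I do not construct a category of arbitrary Morse functions for general $W$.

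The algebraic ingredient is the following.

**Theorem B.** *Let $b,x\in X$, and suppose that no segment from a point of $Wb$ to $x$ meets a mirror. Then these $|W|$ segments form an $R$-basis of $\mathcal H(Wb,Wx)$.*

We quote one result about Hecke algebras. The *freeness theorem* says that the generic Hecke algebra, defined over $\mathbb Z[u_{H,j}^{\pm1}]$ by the relations $\prod_j(T-u_{H,j})=0$, is free of rank $|W|$. It was proved case by case by many authors; see [BCCK, §3] and [CCPP]. It implies that $\mathcal H(W)$ has dimension $|W|$ over the algebraic closure of $\operatorname{Frac}R$. Hence any spanning set of $|W|$ elements is a basis. Section 7 removes the dependence on the case-by-case proofs.

**Origins of the ideas.** Lemma 2.1 is modelled on the collision bounds for billiards of Sinai and of Burago–Ferleger–Kononenko. Section 4 adapts the splitting of Stokes filtrations due to Deligne, Malgrange and Balser–Jurkat–Lutz; see [X] for related braid group representations from Stokes matrices. Lemma 5.2 is a wall-crossing formula of Cecotti–Vafa type. Section 6 follows the pattern of Denef's attractor flow trees and of the broken lines of Gross and Gross–Hacking–Keel. Everything needed from these ideas is proved below.

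## 2. Bounding the size of a tree

**Lemma 2.1.** *Let $G\subset U(V)$ be a finite group, $\mathcal V\subset V$ a finite set, and $c>0$. There is an $N$ with the following property. Suppose that $x_1,\dots,x_n\in V$, $v_0,\dots,v_n\in\mathcal V$ and $w_1,\dots,w_n\in G$ satisfy $x_{k+1}\in x_k+\mathbb R_{\ge0}v_k$ and*
$$v_k-v_{k-1}\perp V^{w_k},\qquad \operatorname{Re}\langle x_k,v_k-v_{k-1}\rangle>c\,|w_kx_k-x_k| .$$
*Then $n\le N$.*

We call such a change of velocity a *kick*.

*Proof.* We use induction on $|G|$. Orthogonal projection to $(V^G)^\perp$ preserves the hypotheses, so assume $V^G=0$. The strict inequality forces $x_k\neq0$. In particular $n=0$ if $G$ is trivial.

Put $\xi_k=x_k/|x_k|$. By compactness of the sphere there is $\eta>0$ such that, for every unit vector $\xi$, the elements $w$ with $|w\xi-\xi|\le3\eta$ generate a proper subgroup.

Move along the polygon $x_1,\dots,x_n$ with the given velocities, and consider the radial velocity $u=\operatorname{Re}\langle x,v\rangle/|x|$. It is nondecreasing on each side, because $|x|$ is convex on lines. At $x_k$ it jumps up by more than $c|w_k\xi_k-\xi_k|$. Since $|u|\le\max_{\mathcal V}|v|$, only boundedly many indices satisfy $|w_k\xi_k-\xi_k|>\eta$. Call these indices large.

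On a side of speed $\sigma>0$, the angle between $x$ and $v$ is $\arccos(u/\sigma)$. The angle swept by $x/|x|$ equals the decrease of this angle, even if the side passes through $0$. Since $u$ is monotone, all sides of speed $\sigma$ together sweep at most $\pi$. Thus
$$\sum_k|\xi_{k+1}-\xi_k|\le\pi|\mathcal V|.$$

The indices that are not large therefore split into boundedly many blocks of consecutive indices, in each of which all $\xi_k$ lie within $\eta$ of one unit vector $\xi$. In such a block $|w_k\xi-\xi|\le3\eta$, so the $w_k$ lie in a proper subgroup. By induction the block has bounded length. ∎

Let $O\subset X$ be an orbit, and put $z_\beta(x)=\langle x,\beta\rangle$ for $\beta\in O$. The orbit lies on a sphere about $0$. So no three of its points are collinear, and $\operatorname{Re}z_\gamma(x)>\operatorname{Re}z_\beta(x)$ exactly when $\gamma$ is closer to $x$ than $\beta$ is.

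Fix $c>0$ with $2c<|\beta-\gamma|$ for all distinct $\beta,\gamma$ in each orbit under consideration. For $\gamma=w\beta$ define
$$g_{\beta\gamma}(x)=\operatorname{Re}(z_\gamma-z_\beta)(x)-c\,|wx-x| .$$
This function is positively homogeneous and vanishes on $V^w$. The triangle inequality gives
$$g_{\beta\gamma}(x+y)\ge g_{\beta\gamma}(x)+g_{\beta\gamma}(y),\qquad g_{\beta\delta}\ge g_{\beta\gamma}+g_{\gamma\delta}. \tag{2.1}$$
If $d=|\beta-\gamma|>0$, then
$$g_{\beta\gamma}(-\beta)=\tfrac12d^2-cd>0,\qquad g_{\beta\gamma}(\gamma-\beta)\ge d^2-2cd>0. \tag{2.2}$$
Changing a velocity by $\gamma-\beta$ at a point where $g_{\beta\gamma}>0$ is a kick.

We need two kinds of subtrees. They obey the rules of §1.3, except that their first edge starts at a prescribed point $x$ with prescribed labels. A *marginal tree from* $(x;\beta,\gamma)$ has only marginal edges. A *branch from* $(x;\lambda,\rho)$ has exactly one stem leaf. Their weights are defined as before.

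**Lemma 2.2.** *If there is a marginal tree from $(x;\beta,\gamma)$, then $(z_\gamma-z_\beta)(x)$ is real and positive, and $g_{\beta\gamma}(x)>0$. The number of edges of a marginal tree or a branch is bounded independently of $x$.*

*Proof.* Both quantities vanish at the end of a leaf. Moving towards the root along an edge adds a positive multiple of $\gamma-\beta$ to $x$. This adds a positive real number to $z_\gamma-z_\beta$, and increases $g_{\beta\gamma}$ by (2.1) and (2.2). At a vertex the first quantity is additive and the second is superadditive. This proves the first assertion.

At a marginal vertex the numbers $\operatorname{Re}z_{\nu_l}$ therefore increase strictly, so there are fewer than $|W|$ children. Passing from the parent to the child $(\nu_{l-1},\nu_l)$ changes the velocity by
$$(\nu_{l-1}-\nu_0)+(\nu_k-\nu_l).$$
This is one kick or two. Lemma 2.1 bounds the height of a marginal tree.

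Along the stem of a branch put $a=a_i-a_j$, $y=e^{at}x(t)$ and $u=(e^{at}-1)/a$. Then
$$dy/du=\lambda-\rho, \tag{2.3}$$
where $(\lambda,\rho)$ are the current labels. Each attached marginal tree gives $y$ a kick, so Lemma 2.1 bounds their number. ∎

## 3. The basis of straight segments

Fix an orbit $O\subset X$. The modules $\mathcal E(x)=\mathcal H(O,Wx)$ form a $W$-equivariant local system on $X$. We regard their elements as combinations of paths in $X$ from $O$ to $x$.

Let $q$ lie on exactly one mirror $H$, and let $B$ be a small ball about $q$. Lift $s=s_H$ to the rotation $\tilde s$ through $2\pi/m$ of the universal cover of $B\setminus H$. For a flat section $p_0$ on this cover, put $p_k=\tilde s^kp_0$. In $X/W$ we have $p_k(\tilde s^my)=p_0(y)T^{m-k}$. So (1.1) becomes
$$p_0=p_m+\sum_{j=1}^{m-1}\hbar_{s^j}\,p_{m-j}. \tag{3.1}$$

Let $\sigma_\beta(x)$ be the segment from $\beta$ to $x$. It is a flat section of $\mathcal E$ away from the *shadows*
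$$\Sigma_{\beta,H}=H-\mathbb R_{\ge0}\beta .$$
Call the real hyperplanes $H+\mathbb R\beta$ *shadow hyperplanes*. A point of $X$ is *clear* if it lies on none of them, and *simple* if it lies on exactly one. Near a simple point, each $\sigma_\beta$ has flat extensions $\sigma_\beta^\pm$ from the two sides.

**Proposition 3.1.** *At a simple point $x$, for either choice of sign,*
$$\sigma_\beta^--\sigma_\beta^+\in\operatorname{span}\{\sigma_\gamma^\pm: g_{\beta\gamma}(x)>0\}.$$

*Proof.* Define a *move* to be a step $(x,\beta)\to(x+u\beta,\gamma)$ with $u\ge0$ and $g_{\beta\gamma}(x+u\beta)>0$. By Lemma 2.1, chains of moves have bounded length. Let $n(x,\beta)$ be the largest $n$ such that chains of length $n$ start at pairs $(x',\beta)$ with $x'$ arbitrarily close to $x$.

This function is upper semicontinuous. It strictly decreases under a move, because the same move can be applied to all nearby points. We use induction on $n(x,\beta)$.

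If $x$ lies on no shadow of $\beta$, there is nothing to prove. Otherwise $x=q-t\beta$ with $q\in H$ and $t>0$. A real hyperplane contains only one complex hyperplane. Hence $x$, and with it the whole segment from $q$ to $x$, avoids $\Sigma_{\beta,H'}$ for all $H'\ne H$. In particular $q$ lies on no other mirror.

Choose a small ball $B$ about $q$ avoiding these shadows. On $B\setminus H$ use the angle $\varphi=\arg(\alpha(\cdot)/\alpha(\beta))$, where $H=\ker\alpha$. Take $p_0=\sigma_\beta$ for $|\varphi|<\pi$. Then $p_k=\sigma_{s^k\beta}$ for $|\varphi-2\pi k/m|<\pi$. At $\varphi=\pi$, with the sides suitably named, (3.1) reads
$$\sigma_\beta^--\sigma_\beta^+=\sum_{j=1}^{m-1}\hbar_{s^j}\,\sigma_{s^{-j}\beta}. \tag{3.2}$$

Fix $\varepsilon\in(0,t)$ with $q-\varepsilon\beta\in B$. Both $\sigma_\beta^\pm$ extend flatly to a thin tube around the segment from $q-\varepsilon\beta$ to $x$. So the jump at $x$ is the transport of the right side of (3.2) along this tube.

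Choose $\tilde x$ very close to $x$, on the prescribed side, with $n(\tilde x,\beta)\le n(x,\beta)$. For a generic choice, the path
$$y(u)=\tilde x+(t-u)\beta,\qquad \varepsilon\le u\le t,$$
has clear endpoints and crosses shadow hyperplanes only at simple points. Put $c'=\min_{\gamma\ne\beta}g_{\beta\gamma}(-\beta)>0$. We claim that at each clear $y(u)$ the transported element is a combination of those $\sigma_\gamma$ with
$$g_{\beta\gamma}(y(u))\ge c'u/2. \tag{3.3}$$

This holds at $u=\varepsilon$, because $g_{\beta,s^{-j}\beta}(q-\varepsilon\beta)\ge c'\varepsilon$ and $\tilde x$ is close to $x$. Between crossings it persists by (2.1).

At a crossing $y$, let $\gamma$ satisfy (3.3). Then $(\tilde x,\beta)\to(y,\gamma)$ is a move, so the induction hypothesis applies to $(y,\gamma)$. The jump of $\sigma_\gamma$ involves only labels $\delta$ with $g_{\gamma\delta}(y)>0$, and these satisfy (3.3) by (2.1). This proves the claim.

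At $u=t$ we obtain $g_{\beta\gamma}(\tilde x)\ge c't/2$. For $\tilde x$ close enough to $x$, this gives $g_{\beta\gamma}(x)>0$. ∎

*Proof of Theorem B.* Perturbing $x$, we may assume it is clear. Any path from $\beta\in O$ to $x$ is homotopic to one that begins with a short segment to a clear point and then crosses shadow hyperplanes only at simple points. It starts as $\sigma_\beta$. By Proposition 3.1 it stays in the span of the straight segments. So these $|W|$ elements span, and by §1.4 they are a basis. ∎

**Lemma 3.2.** *A path of length $L$ from $O$ to a clear point $x$ is a combination of the $\sigma_\beta(x)$ with $|x-\beta|\le L$.*

*Proof.* Deform the path as above, increasing its length arbitrarily little. Between crossings, the distance to each label grows at most at unit speed. At a crossing, a label produces only closer labels. ∎

## 4. Stokes frames

For $y\in X$, let $U(y)$ be the group of $O\times O$ matrices over $R$ with diagonal entries $1$, whose off-diagonal entry $(\beta,\gamma)$ vanishes unless $\operatorname{Re}z_\gamma(y)>\operatorname{Re}z_\beta(y)$. These matrices act on frames of $\mathcal E(y)$, viewed as columns.

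If $\beta\ne\gamma$ and $g_{\beta\gamma}(y)\ge0$, then $\operatorname{Re}z_\gamma(y)>\operatorname{Re}z_\beta(y)$, because $W$ acts freely on $X$. By Proposition 3.1, the frames $(\sigma_\beta)$ at all clear points sufficiently near $y$ therefore lie in one $U(y)$-orbit. Call the frames in this orbit *adapted at $y$*. Strict inequalities persist, so a flat frame adapted at $y$ is adapted at all nearby points.

For $\beta\neq\gamma$ put
$$P_{\beta\gamma}=\{z_\gamma-z_\beta\in\mathbb R\},\quad P^+_{\beta\gamma}=\{z_\gamma-z_\beta\in\mathbb R_{>0}\},\quad K_{\beta\gamma}=\{z_\gamma=z_\beta\}.$$
We call the real hyperplanes $P_{\beta\gamma}$ *walls*. Every mirror is one of the $K_{\beta\gamma}$. A point of a subspace $L$ is *general* if it lies only on those $P_{\beta\gamma}$ and $K_{\beta\gamma}$ that contain $L$.

**Lemma 4.1.** *If $x\in X$ lies on no $P^+_{\beta\gamma}$, there is a unique flat frame along the arc $x_\theta=e^{i\theta}x$, $|\theta|\le\pi/2$, that is adapted at every point.*

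*Proof.* Uniqueness follows from $U(ix)\cap U(-ix)=1$.

For existence, note that each function $\operatorname{Re}(z_\gamma-z_\beta)(x_\theta)$ either vanishes identically, or has exactly one zero, which is interior and is a sign change. Between these zeros the group $U(x_\theta)$ is constant, so flat transport preserves adaptedness.

Suppose $e$ is adapted for all $\theta<\theta_1$, where $\theta_1$ is one of the zeros. Choose $e'$ adapted at $\theta_1$. Then $e'=ue$, with $u\in U(x_\theta)$ for $\theta$ slightly below $\theta_1$.

Factor $u=u''u'$ in this group, so that the off-diagonal entries of $u''$ are supported on pairs whose sign has already changed, and those of $u'$ on the remaining pairs. The entries can be solved for successively, by induction on the number of labels between $\beta$ and $\gamma$.

Now $u'\in U(x_\theta)$ for all $\theta<\theta_1$, and $u''\in U(x_{\theta_1})$. So $u'e=(u'')^{-1}e'$ is adapted for all $\theta\le\theta_1$, and hence slightly beyond. Repeat at each zero. ∎

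The value $e(x)=(e_\beta(x))$ of this frame at $x$ is the *Stokes frame*. It is $W$-equivariant. Adaptedness along a compact arc is an open condition. So if $e(x)$ is defined, then all nearby Stokes frames are flat transports of $e(x)$.

At a general point $x$ of a wall, let $e^\pm$ be the Stokes frames at $e^{\pm i\varepsilon}x$. On $P^+_{\beta\gamma}$, the $+$ side is where $\operatorname{Im}(z_\gamma-z_\beta)>0$. Let $I\subset R$ be the ideal generated by the $\hbar_r$.

**Lemma 4.2.** *At a general point $x$ of a wall, $e_\beta$ does not jump unless $x\in P^+_{\beta\gamma}$ for some $\gamma$. In that case $\gamma$ is unique, $e_\gamma$ does not jump, and*
$$e_\beta^-=e_\beta^++S_{\beta\gamma}(x)\,e_\gamma ,\qquad S_{\beta\gamma}(x)\in I. \tag{4.1}$$

*Proof.* Both frames are adapted for $|\theta|\le\pi/2-\varepsilon$. A nonzero off-diagonal entry $(\beta,\gamma)$ of the transition matrix therefore requires $|\arg(z_\gamma-z_\beta)(x)|<\varepsilon$. For small $\varepsilon$ this means $x\in P^+_{\beta\gamma}$.

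All pairs defining the same wall have parallel differences, and no three labels are collinear. So these pairs are disjoint, which gives the assertions about $\gamma$.

Modulo $I$, the $\sigma_\beta$ have no jumps by (3.2). They then form a flat frame adapted everywhere. By uniqueness $e\equiv\sigma$ modulo $I$, so $S_{\beta\gamma}\in I$. ∎

The multiplier $S_{\beta\gamma}$ is locally constant on the general points of $P^+_{\beta\gamma}$. We will show that it counts marginal trees.

## 5. Two local formulas

From now on each orbit is assumed to satisfy:

**(G0)** If $\beta-\gamma$ is orthogonal to a mirror $H$, then $\gamma\in W_H\beta$.

This excludes finitely many proper subspaces, since $(1-w)V\subset H^\perp$ only for $w\in W_H$.

**Lemma 5.1.** *Near a general point $x_0$ of $K_{\beta\gamma}$, we have $S_{\beta\gamma}=\hbar_r$ if $\beta=r\gamma$ for a reflection $r$, and $S_{\beta\gamma}=0$ otherwise.*

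*Proof.* Suppose $K_{\beta\gamma}$ is not a mirror. Then $x_0\in X$ and Lemma 4.1 applies at $x_0$. All nearby Stokes frames agree, so $S_{\beta\gamma}=0$.

Suppose $K_{\beta\gamma}=H$ is a mirror. By (G0), the walls through $x_0$ come from pairs in one $W_H$-orbit. Put $\beta_k=s^k\beta$, and use the angle $\varphi$ of Section 3 on the universal cover of $B\setminus H$, for a small ball $B$ about $x_0$.

For $0<j<m$, the half-wall $P^+_{\beta_k\beta_{k+j}}$ lies at
$$\varphi\equiv 2\pi k/m+\pi/2+\pi j/m \pmod{2\pi}.$$
So $e_{\beta_k}$ has no jumps for $|\varphi-2\pi k/m|\le\pi/2$. Let $p_k$ be its flat extension from this sector. By equivariance, $p_k=\tilde s^kp_0$.

Let $\varphi$ increase from $0$ to $2\pi$. The section $e_{\beta_0}$ jumps at the angles $\pi/2+\pi j/m$, and at the $j$-th of these $e_{\beta_j}=p_j$. Thus
$$p_0=p_m+\sum_{j=1}^{m-1}S_{\beta_0\beta_j}\,p_j. \tag{5.1}$$

The same reasoning shows that, at any angle, the $m$ independent elements $e_{\beta_k}$ are combinations of the $p_l$, $l\in\mathbb Z$. By (3.1) and its translates, all $p_l$ lie in the span of $p_0,\dots,p_{m-1}$. Since $R$ is a domain, these $m$ sections are independent. Comparing (5.1) with (3.1) gives $S_{\beta,s^j\beta}=\hbar_{s^{-j}}$. ∎

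A *joint* is an intersection of two distinct walls that is not one of the $K_{\beta\gamma}$. At a general point of a joint all the $z_\beta$ are distinct, so the point lies in $X$.

**Lemma 5.2.** *Let $J\subset P_{\beta\gamma}$ be a joint with $\beta-\gamma\notin J$, and let $x\in P^+_{\beta\gamma}$ be a general point of $J$. Whenever $x\in P^+_{\nu\delta}$, we have $\nu-\delta\notin J$. For small $\varepsilon>0$ put*
$$S^{\rm root}_{\nu\delta}=S_{\nu\delta}(x-\varepsilon(\nu-\delta)),\qquad S^{\rm leaf}_{\nu\delta}=S_{\nu\delta}(x+\varepsilon(\nu-\delta)).$$
*Then*
$$S^{\rm root}_{\beta\gamma}=\sum\ \prod_{l=1}^{k-1}\operatorname{sgn}\omega(\nu_{l-1}-\nu_l,\nu_l-\nu_{l+1})\ \prod_{l=1}^kS^{\rm leaf}_{\nu_{l-1}\nu_l}.$$
*The sum is over chains $\beta=\nu_0,\dots,\nu_k=\gamma$ with $k\ge1$ and $x\in P^+_{\nu_{l-1}\nu_l}$ for all $l$. None of the signs is zero.*

*Proof.* Let $A$ be the real $2$-plane $\omega$-orthogonal to $J$. Then $x\in P_{\nu\delta}$ exactly when $\nu-\delta\in A$. Since $\beta-\gamma\in A\setminus J$, the form $\omega$ is nondegenerate on $A$, and $V=J\oplus A$.

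The function $\ell(a)=\langle x,a\rangle$ is real and nonzero on $A$. Regard it as the horizontal coordinate. Choose a small upward vector $n\in A$ with $\ell(n)=0$ and $\omega(n,a)>0$ whenever $\ell(a)>0$. For rightward vectors, $\omega(a,a')>0$ then means that $a$ has the greater slope.

The set $Q=O\cap(\beta+A)$ lies on a circle, and its points have distinct horizontal coordinates. Near $x$, the section $e_\nu$ with $\nu\in Q$ jumps only by sections $e_\delta$ with $\delta\in Q$ to the right of $\nu$.

Put $\epsilon(\delta)=1$ on the closed upper arc of the circle and $\epsilon(\delta)=-1$ elsewhere. If $\nu,\delta,\nu'\in Q$ are in left to right order, convexity gives
$$\operatorname{sgn}\omega(\nu-\delta,\delta-\nu')=\epsilon(\delta). \tag{5.2}$$

Let $d$ and $u$ be the columns $(e_\nu)_{\nu\in Q}$ at $x-n$ and $x+n$. Put $(p_\delta,p'_\delta)=(u_\delta,d_\delta)$ if $\epsilon(\delta)=1$, and $(p_\delta,p'_\delta)=(d_\delta,u_\delta)$ otherwise. With $D=\operatorname{diag}(\epsilon)$, we have $p'-p=D(d-u)$.

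Travel from $x-n$ to $x+n$ along the right half of a small circle in $x+A$. Each $P^+_{\nu\delta}$ through $x$ is crossed once, from $-$ to $+$, in order of increasing slope of $\delta-\nu$. Consider the moment when $P^+_{\nu\delta}$ is crossed. By (5.2), $e_\delta$ has already made all its jumps if $\epsilon(\delta)=1$, and none of them if $\epsilon(\delta)=-1$. So it equals $p_\delta$. Hence $d-u=S^{\rm root}p$.

Along the left half circle the order of the crossings is reversed, so $d-u=S^{\rm leaf}p'$. Combining the two equations gives
$$S^{\rm root}p=\big(S^{\rm leaf}+S^{\rm leaf}DS^{\rm root}\big)p .$$

The column $p$ is a unitriangular transform of $u$, so we may cancel it. The matrices $S$ are strictly triangular, and therefore
$$S^{\rm root}=\sum_{k\ge1}S^{\rm leaf}(DS^{\rm leaf})^{k-1}.$$
By (5.2), this is the stated formula. ∎

**Remark.** This argument also explains why vertices of higher valence have multiplicity $\pm1$. Translate the $k$ walls of a chain generically, to $\{h_{l-1}=h_l\}$ with $h_l=\operatorname{Im}z_{\nu_l}+\text{const}$. In a trivalent resolution, an edge $(\nu_a,\nu_b)$ lies in $\{h_a=h_b\}$. Along it, $\epsilon(\nu_l)(h_l-h_a)$ strictly increases for $a<l<b$, and the label $\nu_l$ must appear where this quantity vanishes. So each edge splits at the first such zero. There is thus exactly one resolution for a given incoming line, and by (5.2) it has the sign (1.2).

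## 6. Counting trees

### 6.1. Marginal trees

**Proposition 6.1.** *For $x\in P^+_{\beta\gamma}$ outside a countable union of proper subspaces of $P_{\beta\gamma}$, there are finitely many marginal trees from $(x;\beta,\gamma)$. Their signs are nonzero, and their weights sum to $S_{\beta\gamma}(x)$.*

*Proof.* Call a line of direction $\beta-\gamma$ in $P_{\beta\gamma}$ *good* if it is contained in no joint, and meets $K_{\beta\gamma}$ and each transverse joint of $P_{\beta\gamma}$ in a general point. This excludes finitely many proper subspaces of the space of such lines. On a good line, interpret $S_{\beta\gamma}(x)$ as the value just beyond $x$ in the direction $\beta-\gamma$.

Follow a good line from $x$ until it reaches $K_{\beta\gamma}$. Lemmas 5.1 and 5.2 give
$$S_{\beta\gamma}(x)=L_{\beta\gamma}+\sum_{x_J}\ \sum_{\text{chains},\ k\ge2}\pm\prod_{l=1}^kS_{\nu_{l-1}\nu_l}(x_J). \tag{6.1}$$
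Here $L_{\beta\gamma}$ is the value in Lemma 5.1, the $x_J$ are the joint crossings after $x$, and the sign is (1.2).

Marginal trees decompose in the same way. The one-edge tree, when it exists, has weight $L_{\beta\gamma}$. For any other tree, Lemma 2.2 places the first vertex on every $P^+_{\nu_{l-1}\nu_l}$. No three labels are collinear, so this vertex is one of the $x_J$, and its labels form one of the chains.

To iterate (6.1), the new lines must also be good. The point $x_J\in J$ depends linearly and surjectively on the original line. Since $\nu_{l-1}-\nu_l\notin J$, the space $J$ parametrises all lines of that direction in $P_{\nu_{l-1}\nu_l}$. So each round of iteration excludes only finitely many further proper subspaces of starting points.

Outside their union, there are finitely many trees of each height. By Lemma 2.2 there are finitely many in total. After $n$ rounds, with $n$ large, (6.1) expresses $S_{\beta\gamma}(x)$ as the sum of all their weights plus unfinished terms. Each unfinished term has at least $n$ factors in $I$. Since $\bigcap_nI^n=0$, the proposition follows. ∎

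### 6.2. Branches

We impose three conditions on each pair $O_i,O_j$ with $i<j$.

**(G1)** No difference $\lambda-\rho$, with $\lambda\in O_i$ and $\rho\in O_j$, lies on a wall or a shadow hyperplane of either orbit.

**(G2)** The two orbits have no wall in common.

**(G3)** The distances $|b_i-wb_j|$, $w\in W$, are distinct.

Each individual requirement excludes a proper real affine subspace for one of $b_i,b_j$ when the other is fixed. So these conditions hold almost everywhere.

Prefixing paths by $h\in\mathcal H_{ij}$ gives a flat equivariant map $\Theta^h$ from the local system of $O_i$ to that of $O_j$. In Stokes frames write
$$\Theta^he_\lambda(x)=\sum_\rho\Theta^h_{\lambda\rho}(x)\,e_\rho(x).$$
The entries are constant on the cones cut out by the walls of the two orbits. Using (G1) and equivariance, define
$$\Phi_{ij}(h)=\sum_{[\lambda,\rho]}\Theta^h_{\lambda\rho}(\lambda-\rho)\,[\lambda,\rho].$$
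Thus each matrix entry is evaluated at its own critical point.

**Proposition 6.2.** *For $x$ outside a countable union of real hyperplanes depending only on $b_i$ and $b_j$, there are finitely many branches $\Gamma$ from $(x;\lambda,\rho)$. Their stem vertices are trivalent, their signs are nonzero, and*
$$\Theta^h_{\lambda\rho}(x)=\sum_\Gamma\operatorname{wt}(\Gamma)\,\Phi_{ij}(h)_{\operatorname{end}(\Gamma)}.$$
*The last factor is the coefficient of the generator labelling the stem leaf.*

*Proof.* By (2.3), a stem edge follows the ray $x+\mathbb R_{\ge0}(\lambda-\rho)$ up to positive scalars. Such scalars affect neither the matrix entries nor the counts of marginal trees.

By (G1), every direction $\lambda'-\rho'$ is transverse to every wall. So each successive crossing point depends linearly and surjectively on $x$, as a point of its wall. Outside countably many hyperplanes, all crossing points are therefore general, lie on a wall of only one orbit by (G2), and satisfy Proposition 6.1.

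Write $\Theta=\Theta^h$. By (4.1), the jumps of $\Theta_{\lambda\rho}$ are
$$\Theta^-_{\lambda\rho}-\Theta^+_{\lambda\rho}=\begin{cases}S_{\lambda\lambda'}\Theta_{\lambda'\rho}&\text{on }P^+_{\lambda\lambda'},\\ -\Theta_{\lambda\rho'}S_{\rho'\rho}&\text{on }P^+_{\rho'\rho}.\end{cases}$$
The ray crosses $P^+_{\beta\gamma}$ from $-$ to $+$ when $\omega(\lambda-\rho,\gamma-\beta)>0$. It ends in the cone containing $\lambda-\rho$. Summing over its crossings $y$ gives
$$\begin{aligned}\Theta_{\lambda\rho}(x)=\Theta_{\lambda\rho}(\lambda-\rho)&+\sum_{y\in P^+_{\lambda\lambda'}}\operatorname{sgn}\omega(\lambda-\lambda',\lambda'-\rho)\,S_{\lambda\lambda'}(y)\,\Theta_{\lambda'\rho}(y)\\&+\sum_{y\in P^+_{\rho'\rho}}\operatorname{sgn}\omega(\lambda-\rho',\rho'-\rho)\,\Theta_{\lambda\rho'}(y)\,S_{\rho'\rho}(y).\end{aligned}$$

These signs are nonzero by (G1). They agree with (1.2): the true stem velocity differs from the difference of its labels by a real multiple of $y$, and $y$ is $\omega$-orthogonal to the marginal velocity.

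By Lemma 2.2, the first vertex of a branch must lie at one of these crossings. It has only one marginal child, since the pairs defining one wall are disjoint. So the three terms correspond to a bare stem, a first marginal tree on the left, and a first marginal tree on the right.

Substitute Proposition 6.1 and iterate. Every partial branch extends to a branch by letting its stem run on. So the iteration stops by Lemma 2.2. ∎

### 6.3. Proof of Theorem A

**Genericity.** We need each $\lambda-\rho$, with $(\lambda,\rho)\in O_0\times O_2$, to avoid the walls of $O_1$ and the exceptional sets of Proposition 6.2 for $(O_0,O_1)$ and $(O_1,O_2)$. The first exceptional set does not depend on $b_2$, and the second does not depend on $b_0$. The bad triples form a countable union of semialgebraic sets, and by Fubini's theorem they have measure zero.

**Finiteness and multiplicativity.** The root edge is a downward gradient trajectory leaving a minimum. It is therefore constant, equal to $x=(\lambda-\rho)/(a_0-a_2)$. This point lies on no wall, so by Lemma 2.2 the first vertex has no marginal child.

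A tree with root labels $(\lambda,\rho)$ thus consists of a label $\nu\in O_1$, a branch from $(x;\lambda,\nu)$ and a branch from $(x;\nu,\rho)$. Proposition 6.2 gives (1).

Since $W$ acts freely on labels, counting modulo $W$ amounts to fixing $(\lambda,\rho)$. From $\Theta^{h'h}=\Theta^{h'}\circ\Theta^h$ we get
$$\Phi_{02}(h'h)_{[\lambda,\rho]}=\sum_{\nu\in O_1}\Theta^h_{\lambda\nu}(x)\,\Theta^{h'}_{\nu\rho}(x).$$
By Proposition 6.2, the right side is the coefficient of $[\lambda,\rho]$ in $\mu^2(\Phi_{12}h',\Phi_{01}h)$.

**Bijectivity.** By (G1), no segment from $O_j$ to $O_i$ meets a mirror. By Theorem B these segments, modulo $W$, form a basis of $\mathcal H_{ij}$. Let $h$ be the segment from $\rho_0$ to $\lambda_0$, and let $d$ be its length.

We may compute $\Phi_{ij}(h)_{[\lambda,\rho]}$ as $\Theta^h_{\lambda\rho}(y)$ at $y=\lambda+t(\lambda-\rho)$ with $t$ large. This point is clear for both orbits, and
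$$|y-\rho|=|y-\lambda|+|\lambda-\rho|.$$
By adaptedness, $e_\lambda(y)$ is $\sigma_\lambda(y)$ plus a combination of shorter segments. The map $\Theta^h$ adds $d$ to lengths. By Lemma 3.2 and adaptedness, a path shorter than $|y-\rho|$ has zero $e_\rho$-coefficient.

So the coefficient vanishes if $|\lambda-\rho|>d$. If $[\lambda,\rho]=[\lambda_0,\rho_0]$, then $\Theta^h\sigma_\lambda(y)=\sigma_\rho(y)$ and the other terms are shorter, so the coefficient is $1$. By (G3), $\Phi_{ij}$ is unitriangular. This proves (2).

**The algebra.** Take the cone inside $X$, and so thin that $b_i$ is the point of $O_i$ closest to $b_j$. Let $\iota_{ij}$ be the segment from $b_j$ to $b_i$. By (2), $\Phi_{ij}(\iota_{ij})=[b_i,b_j]$. These segments are invertible, and $\iota_{12}\iota_{01}=\iota_{02}$ by convexity.

Hence the continuation maps are isomorphisms. The induced product on $C_{02}\cong\mathcal H_{02}$ is $(k',k)\mapsto k'\iota_{02}^{-1}k$. The map $k\mapsto k\iota_{02}^{-1}$ identifies this algebra with $\mathcal H(W)$, proving (3).

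**Real groups.** The map $(\theta,v)\mapsto e^{i\theta}v$ on $\mathbb R\times V_{\mathbb R}$ is real analytic, and its image lies in no real affine hyperplane of $V$. So preimages of hyperplanes have measure zero, and all the genericity arguments apply.

The form $\omega$ vanishes on $e^{i\theta}V_{\mathbb R}$. Since no sign is zero, every marginal tree is a single edge. All trees are therefore trivalent.

A tree with $k$ marginal leaves is determined by $k$ stem lengths and $k$ leaf lengths. The equations are $z_\gamma-z_\beta=0$ at the $k$ leaf ends. Their imaginary parts do not involve the leaf lengths. They are triangular in the stem lengths, with nonzero diagonal by (G1). Each real part involves only its own leaf length, with derivative $-|\beta-\gamma|^2$. So the Jacobian is invertible, which proves (4). ∎

## 7. Consequences for generic Hecke algebras

The proof of Proposition 3.1 needs only that the constant term of the Hecke relation is a unit. For a unit constant term $a$, replace $p_m$ by $ap_m$ in (3.1), and $\sigma_\beta^+$ by $a\sigma_\beta^+$ in the jump across a shadow of $\beta$. The rest of the proof is unchanged.

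So the straight segments span the generic Hecke algebra over $\mathbb Z[u_{H,j}^{\pm1}]$. By the proof of [BMR, Theorem 4.24] (see also [BCCK, §3]), if this algebra is spanned by $|W|$ elements, then it is free of rank $|W|$. This proves the freeness theorem without the classification, and shows that Theorem B holds with generic parameters.

We also obtain the parabolic freeness conjecture studied in [CC]. I know of no earlier proof covering all cases.

**Corollary C.** *For every parabolic subgroup $W'\subset W$, the generic Hecke algebra of $W$ is free of rank $[W:W']$, as a left and as a right module, over the Hecke algebra of $W'$ with the inherited parameters.*

*Proof.* Let $W'$ be the stabiliser of $p\in V$, and let $B$ be a small ball about $p$. The Hecke algebra of $W'$ acts through paths in $(B\cap X)/W'$.

Choose $x\in X$ generically, so that the segments from $p$ to the points $y\in Wx$ meet only mirrors through $p$. On each such segment choose a point $y'\in B\setminus\{p\}$. Then choose $b$ generic and very close to $p$.

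For $w'\in W'$, the segment from $w'b$ to $y$ is homotopic in $X$ to the broken path through $y'$. Indeed, the triangle between them avoids the mirrors not containing $p$, because it is thin. It avoids each mirror $\ker\alpha$ containing $p$, because $\alpha(y')$ is a positive multiple of $\alpha(y)$.

Let $M_y$ be the module of paths from $W'b$ to $y'$ in $B\cap X$, modulo the Hecke relations of $W'$. It is free of rank one over the Hecke algebra of $W'$. By Theorem B for $W'$, the segments from the points $w'b$ to $y'$ are a basis of it.

Let $y$ run over representatives of the $W'$-orbits in $Wx$. Appending the segment from $y'$ to $y$ gives a map of left modules
$$\bigoplus_yM_y\longrightarrow\mathcal H(Wb,Wx).$$
By Theorem B for $W$, it takes a basis to a basis. Its target is isomorphic to the left regular module of the Hecke algebra of $W$. For right modules, apply the same argument to the segments from $Wx$ to $Wb$. ∎
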